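\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bc}{\mathbb C}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fq}{\mathfrak q}
\newcommand{\cH}{\mathcal H}
\newcommand{\nb}{\bar\nabla}
\newcommand{\ve}{\varepsilon}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\rad}{\operatorname{rad}}

\begin{document}

\title[Local rigidity in large dimension]{Local rigidity of complex hyperbolic lattices of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a torsion-free uniform lattice of $SU(n,1)$, and let $\rho$ be a homomorphism from $SU(n,1)$ to a real algebraic group $G$. Suppose that $n$ is large compared with the number and the degrees of the symmetric powers occurring in the Lie algebra of $G$. We prove that every small deformation of $\rho|_\Gamma$ is, up to a unipotent part, a twist of $\rho$ by its centralizer. No positivity hypothesis is needed. For congruence lattices of simple type and large $n$ it is enough that $\dim G\le 2^{n^{1/60}}$, and we then find all small deformations. In particular these lattices have no non-abelian free quotient. The proof rests on a Gaussian law for the fourth moments of harmonic one-forms on ball quotients.
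\end{abstract}

\maketitle

\section{Introduction}

By Weil's theorem an irreducible uniform lattice of a semisimple Lie group $L$ cannot be deformed inside $L$, Fuchsian groups apart. One may still try to deform it inside a larger group $G$. The superrigidity theorems of Margulis and Corlette leave only the cases $L=SO(n,1)$ and $L=SU(n,1)$. In the first case, bending gives deformations with larger Zariski closure in every dimension \cite{JM,KK}. In the second, Goldman and Millson \cite{GM1} found that a uniform lattice moves in $SU(n+1,1)$ only through the centralizer of $L$. Their theorem was extended to several other targets by Kim--Klingler--Pansu \cite{KKP}, Klingler \cite{Kl} and Kim--Zhang \cite{KZ2}. For maximal representations in Hermitian groups there are also global results \cite{Po,KM}. Behind these works is the question of whether rigidity holds for an arbitrary homomorphism $\rho:SU(n,1)\to G$.

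Let $L=SU(n,1)$ and $V=\bc^{n+1}$, and let $d_m$ be the multiplicity of $S^mV$ in the $L$-module $\fg^\bc$. By Raghunathan \cite{Ra}, only these summands and their duals contribute to $H^1(\Gamma,\fg)$. They do contribute for suitable congruence lattices \cite[Ch.~VIII]{BW}. A class $\phi$ tangent to a deformation satisfies $[\phi,\phi]=0$ in $H^2(\Gamma,\fg)$. The local results just quoted pair this equation with a power of the K\"ahler class, and they apply when the resulting quadratic form has a sign. In \cite[Theorem 1.1]{KZ2} the hypothesis is that some $L$-invariant linear form $\ell$ on $\fg$ satisfies
\begin{equation}\label{pos}
\ell([X,iX])>0
\end{equation}
for every non-zero $X$ in the part $S^m(\bc^n)\otimes\mathbb R^{d_m}$ of $\fg$, $m\ge1$. This is a property of particular real forms. It fails for every complex group $G$ in which some $S^mV$ with $m\ge 1$ occurs. It can also fail when the centralizer $Z_G(L)$ is compact; see \S\ref{examples}.

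We show here that positivity is not needed when $n$ is large. Throughout the paper, $\Gamma\subset L$ is a torsion-free uniform lattice, $G$ is the group of real points of a linear algebraic group, and $\rho:L\to G$ is a Lie group homomorphism. Call a homomorphism $\Gamma\to G$ \emph{almost standard} if it is conjugate to one of the form
\[
\gamma\longmapsto u(\gamma)\,\chi(\gamma)\,\rho(\gamma).
\]
Here $\chi:\Gamma\to Z_G(L)$ is a homomorphism, and $u(\gamma)$ lies in a unipotent subgroup $U$ normalized by $\rho(L)$ and $\chi(\Gamma)$. Call it \emph{standard} if $U$ can be taken trivial. Thus the semisimplification of an almost standard representation is standard. The factor $u$ cannot be dropped in general, since $H^1(\Gamma,V)$ gives affine deformations in $SL(n+2,\bc)$.

In the following statements $n_0$ is an absolute constant.

\begin{thm}\label{main1}
Let $n\ge n_0$, and suppose that
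\[
\sum_{m\ge1} m\,d_m\le n^{1/60}.
\]
Then every homomorphism $\Gamma\to G$ sufficiently close to $\rho|_\Gamma$ is almost standard. If $G$ is semisimple and $Z_G(L)$ is compact, it is standard.
\end{thm}

Nothing further is assumed about $\Gamma$. The theorem applies, for all large $n$, to each family of embeddings given by a fixed tensor construction, in any real or complex form (Corollary \ref{tensor}). It excludes Zariski dense deformations whenever $G$ is semisimple and $\rho(L)$ is not normal in it.

A \emph{congruence lattice of simple type} is a congruence subgroup of the special unitary group of a Hermitian form over a CM field, the form having signature $(n,1)$ at one place and being definite at the others. For these lattices the target may be far larger, and the conclusion is more precise.

\begin{thm}\label{main2}
Let $n\ge n_0$, let $\Gamma$ be a congruence lattice of simple type, and suppose that
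\[
\dim G\le 2^{\,n^{1/60}}.
\]
Then every homomorphism $\Gamma\to G$ sufficiently close to $\rho|_\Gamma$ is conjugate to $\gamma\mapsto\exp(\tau(\gamma))\rho(\gamma)$, where $\tau$ is a cocycle with values in an abelian $L$-invariant subalgebra of $\fg$. In particular it is almost standard. It is standard if no $L$-submodule of $\fg$ isomorphic to $(S^mV)_{\mathbb R}$, $m\ge1$, is an abelian subalgebra.
\end{thm}

Every such cocycle defines a homomorphism, so the list of small deformations is complete. The bound is independent of the field and of the level, and it eventually exceeds every power of $n$. The theorem has content even when $\rho$ is trivial.

\begin{cor}\label{free}
For $n\ge n_0$, a uniform torsion-free congruence lattice of simple type in $SU(n,1)$ has no non-abelian free quotient. Its ball quotient has no non-constant holomorphic map to a curve of genus at least two.
\end{cor}

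By contrast, real hyperbolic lattices of simple type virtually have such quotients in every dimension \cite{Lu}.

We use the whole equation $[\phi,\phi]=0$, and for this we need lower bounds for cup products. Venkataramana \cite{Ve} proved that cup products on congruence ball quotients are non-zero after a Hecke translation. Here we must treat the given classes. The norm of a cup product is an integral of a product of four automorphic forms. Our main analytic result, Theorem \ref{wick}, says that for large $n$ these integrals obey Wick's formula for Gaussian variables.

To prove it we pair the four factors in two different ways and use the positivity of each pairing. This idea is due to Bernstein--Reznikov \cite{BR} and to the conformal bootstrap, which was applied to spectral geometry by Bonifacio--Hinterbichler \cite{BH} and Kravchuk--Maz\'a\v c--Pal \cite{KMP}. What is new is that, for the forms contributing to $H^1$, these constraints become so tight as $n\to\infty$ that they determine the moments. The passage from cup products to deformations is that of Goldman--Millson \cite{GM2}.

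\section{Preliminaries}

\subsection{Notation}
We give $V$ the form $|z_1|^2+\dots+|z_n|^2-|z_0|^2$. Put $M=S(U(n)\times U(1))$, let $B=L/M$ be the unit ball of $\bc^n$, and let $\omega$ be the K\"ahler form. The sign $\int$ denotes integration over $\Gamma\backslash L$ for the invariant probability measure, and $\|\cdot\|$ is the $L^2$-norm.

Let $\nabla_k$ and $\nb_k$ be the right derivatives on $\Gamma\backslash L$ given by the elementary matrices $E_{k0},E_{0k}\in\fl^\bc$. They are complex conjugate, and the adjoint of $\nabla_k$ is $-\nb_k$. Hence
\begin{equation}\label{comm}
\|\nabla_kf\|^2-\|\nb_kf\|^2=\langle[\nabla_k,\nb_k]f,f\rangle,\qquad [\nabla_k,\nb_k]=E_{kk}-E_{00}.
\end{equation}

Each finite dimensional $L$-module $W$ carries a metric invariant under the compact form $SU(n+1)$; on tensors we take the usual one. We view $W$-valued forms on $\Gamma\backslash B$ as $M$-equivariant functions on $\Gamma\backslash L$. By Kuga's lemma \cite[Ch.~II]{BW}, the Laplacian is then the difference of the Casimir operators of $W$ and of $\Gamma\backslash L$. So harmonic projection commutes with every $M$-equivariant algebraic operation on $W$-valued forms.

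Let $P_m=S^mV^*$, the space of polynomials of degree at most $m$ on $\bc^n$; thus $\bar P_m\cong S^mV$. Let $S_m\subset P_m$ be the space of symmetric $m$-tensors in $z_1,\dots,z_n$, and put $D_m=\dim S_m$. Let
\[
C_j:S_r\otimes\bar S_{r'}\to S_{r-j}\otimes\bar S_{r'-j}
\]
be the contraction of $j$ pairs of indices. By Schur's lemma, the partial trace of the identity of $S_r$ down to $S_j$ is the scalar $D_r/D_j$. The Hilbert--Schmidt norm of $C_j$ is therefore given by
\begin{equation}\label{HS}
\|C_j\|_{HS}^2=D_rD_{r'}/D_j .
\end{equation}

\subsection{Harmonic one-forms and Eichler integrals}

\begin{thm}[\cite{Ra}; {\cite[Theorem 1.4.1]{Kl}}, {\cite[Theorem 1.1]{KZ1}}]\label{ES}
Let $n\ge2$. If $W$ is an irreducible complex $L$-module, then $H^1(\Gamma,W)=0$ unless $W$ is some $P_m$ or $\bar P_m$. For $m\ge1$, every harmonic $P_m$-valued one-form is of type $(1,0)$ and takes values in $S_m$.
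\end{thm}

Let $\cH_m$ be the space of these forms, and let $\cH_0$ be the space of holomorphic one-forms. We call $m$ the \emph{degree}.

The lift to $B$ of $\sigma\in\cH_m$ is $d\Phi/(m+1)$, where $\Phi:B\to P_m$ is holomorphic and equivariant up to constants. The condition on the values says that the polynomials $\partial_k\Phi(z)$ vanish to order $m$ at $z$. Put $F(z)=\Phi(z)(z)$. Differentiating $m$ times, we see that $\Phi(z)$ is the Taylor polynomial of $F$ of order $m$ at $z$.

Regard $F$ as a homogeneous function of degree $m$ on the negative cone of $V$. Then $F\circ\gamma-F\in P_m$ for $\gamma\in\Gamma$. For $g\in L$ we expand
\[
F(g(z,1))=\sum_{j\ge0}F_j(z),
\]
with $F_j$ homogeneous of degree $j$, and we suppress the dependence on $g$. For $j>m$, $F_j$ is an $S_j$-valued function on $\Gamma\backslash L$. The form $\sigma$ itself is the symmetric tensor $F_{m+1}$, one of whose indices serves as the form index.

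The matrices $E_{k0}$ and $E_{0k}$ act by the vector fields $z_0\partial_k$ and $z_k\partial_0$. Thus
\begin{equation}\label{rules}
\nabla_kF_j=\partial_kF_{j+1},\qquad \nb_kF_j=(m+1-j)\,z_kF_{j-1}\qquad(j>m).
\end{equation}
Right translation by $\operatorname{diag}(A,t)\in M$ replaces $F_j(z)$ by $t^mF_j(t^{-1}Az)$, and $t^{-1}A$ runs over all of $U(n)$.

For $\sigma,\sigma'\in\cH_m$ we put
\[
(\sigma,\sigma')=\int\sigma(e_1)\overline{\sigma'(e_1)},\qquad
\|\sigma\|_4=\Big(\int|\sigma(e_1)|^4\Big)^{1/4}.
\]
Unit vectors and orthonormal families in $\cH_m$ will refer to $(\cdot,\cdot)$. Write $\sigma^i$ for the components of $\sigma$ in an orthonormal basis of $S_{m+1}$. By Schur's lemma, $\int\sigma^i\overline{\sigma'^{\,j}}=(\sigma,\sigma')\delta^{ij}$. Integration by parts in \eqref{rules} gives
\begin{equation}\label{two}
\int F_j(e_1)\overline{F'_j(e_1)}=\binom{j}{m+1}^{-1}(\sigma,\sigma').
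\end{equation}

\begin{lemma}\label{apriori}
For $j>m$, the $L^4$-norm of $F_j(z)$ is at most $2^j|z|^j\|\sigma\|_4$.
\end{lemma}

\begin{proof}
We may take $z=e_1$. By Bol's identity, the $(m+1)$-st derivative of $t\mapsto F(g(te_1,1))$ transforms with weight $m+2$ under $SU(1,1)$. Its $L^4$-norm in $g$ is therefore $(m+1)!\,(1-|t|^2)^{-(m+2)/2}\|\sigma\|_4$. Now apply Cauchy's formula on the circle $|t|=1/2$.
\end{proof}

\subsection{Forms of type $(1,1)$}\label{HR}
Let $W$ be an irreducible module of tensors. Consider closed $W$-valued $(1,1)$-forms $\eta=(\eta_{k\bar l})$ with values in a fixed $M$-submodule on which the $L$-invariant Hermitian form agrees with the metric. Put $\Lambda\eta=\sum_k\eta_{k\bar k}$ and
\[
Q(\eta,\eta')=\int\big(\langle\eta,\eta'\rangle-\langle\Lambda\eta,\Lambda\eta'\rangle\big).
\]
This is a non-zero multiple of the integral of $\eta\wedge\bar\eta'\wedge\omega^{n-2}$, so it depends only on the cohomology classes.

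If $W$ is non-trivial there are no harmonic $0$-forms. Then $Q(\eta,\eta')$ is the $L^2$-product of the harmonic projections, and $Q$ is positive semidefinite. If $W=\bc$, let $\eta^\circ$ be the trace-free part of the harmonic projection of $\eta$. Then
\begin{equation}\label{index}
Q(\eta,\eta')=\int\langle\eta^\circ,\eta'^\circ\rangle-\Big(1-\frac1n\Big)\int\Lambda\eta\cdot\overline{\int\Lambda\eta'} .
\end{equation}

For $\sigma\in\cH_m$, $\sigma'\in\cH_{m'}$ and $j\le\min(m,m')$, the tensor $C_j(\sigma\otimes\bar\sigma')$ is a closed $(1,1)$-form. Indeed it is obtained from $\sigma\wedge\bar\sigma'$ by an $L$-invariant contraction of the coefficients.

\subsection{Deformations}
We need the theorem of Goldman--Millson \cite{GM2} in a form that keeps track of subalgebras, so we include a proof.

\begin{prop}\label{kuranishi}
To every $\rho':\Gamma\to G$ sufficiently close to $\rho|_\Gamma$ one can attach a harmonic $\fg$-valued one-form $\phi$ with the following properties.
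\begin{enumerate}
\item The form $[\phi,\phi]$ is exact.
\item Suppose that $\phi$ takes values in an $L$-invariant subalgebra $\fh$, with connected subgroup $H$. Then $\rho'$ is conjugate to $\gamma\mapsto h(\gamma)\rho(\gamma)$ with $h(\gamma)\in H$. If $\fh$ is abelian, then $h=\exp\tau$ for an $\fh$-valued cocycle $\tau$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $d$ be the flat connection defined by $\rho$. Then $\rho'$ is the holonomy of $d+\vartheta$, where $\vartheta$ is a small $\fg$-valued form with $d\vartheta+\frac12[\vartheta,\vartheta]=0$. By the implicit function theorem we may choose the gauge so that $d^*\vartheta=0$. Let $\phi$ be the harmonic part of $\vartheta$.

The K\"ahler identities for harmonic bundles \cite[\S2]{Si} provide a second differential $d^c$ on $\fg^\bc$-valued forms. It is a derivation of the bracket, it has the same Laplacian $\Delta$ as $d$, and it anticommutes with $d$ and $d^*$. Write $\vartheta=\phi+d^c\psi+\vartheta'$ with $\vartheta'$ in the image of $d^{c*}$. Then $d^*\vartheta'=d^{c*}\vartheta'=0$, which gives $\|dd^c\vartheta'\|=\|\Delta\vartheta'\|$. On the other hand
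\[
dd^c\vartheta'=-d^cd\vartheta=[d^c\vartheta',\vartheta].
\]
So $\|\Delta\vartheta'\|\le C\|\vartheta\|_\infty\|\Delta\vartheta'\|$, where $C$ depends only on $\Gamma$ and $\rho$. Hence $\vartheta'=0$ when $\vartheta$ is small. It follows that the closed form $[\phi,\phi]$ lies in $\operatorname{im}d+\operatorname{im}d^c$. It has no harmonic part, and (1) follows.

For (2), write $\vartheta=\vartheta_1+\vartheta_2$ according to the decomposition $\fg=\fh\oplus\fh^\perp$ into $L$-modules. The form $\vartheta_2$ is coclosed and has no harmonic part. Moreover $-d\vartheta_2$ is the $\fh^\perp$-component of $[\vartheta_1,\vartheta_2]+\frac12[\vartheta_2,\vartheta_2]$. Hence $\|\vartheta_2\|\le C\|\vartheta\|_\infty\|\vartheta_2\|$, and $\vartheta_2=0$. Integrating the $\fh$-valued form $\vartheta$ on $B$ gives (2).
\end{proof}

\subsection{The spectral gap}
Arithmetic enters only through the following condition on smooth functions $f$ on $\Gamma\backslash L$:
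\begin{equation}\tag{G}
\|\nabla_1f\|^2\ge\tfrac3{16}\|f\|^2\quad\text{whenever }\textstyle\int f=0\text{ and }[\nabla_1,\nb_1]f=0.
\end{equation}

\begin{lemma}\label{gap}
Congruence lattices of simple type satisfy {\rm(G)}.
\end{lemma}

\begin{proof}
A rational plane of signature $(1,1)$ defines a rational subgroup, which is the norm one group of a quaternion algebra. Its non-compact factor is conjugate to the $SU(1,1)$ generated by $\nabla_1$ and $\nb_1$. By Burger--Sarnak \cite{BS}, the restriction of $L^2(\Gamma\backslash L)$ to this subgroup is supported in its automorphic dual. By \cite{JL} and \cite{GJ}, the non-trivial spherical representations in this dual have Laplace eigenvalue at least $3/16$. By Moore's ergodicity theorem, the only invariant vectors are the constants.
\end{proof}

\section{Fourth moments of harmonic forms}

From now on $n$ is larger than a suitable absolute constant, and all implied constants are absolute. Put
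\[
N=n^{1/60},\qquad J=\lfloor n^{1/50}\rfloor,\qquad \ve=e^{-J}.
\]
Note that $n^{CN}\ve\to0$ for every fixed $C$. Call a degree $m$ \emph{admissible} if $m\le N$ and if either $m\ge1$ or $\Gamma$ satisfies (G).

\begin{thm}\label{wick}
Let $\sigma_1,\dots,\sigma_4$ be unit vectors of admissible degrees $m_1,\dots,m_4$, with $m_1+m_2=m_3+m_4$. Then
\begin{equation}\label{eqwick}
\int\sigma_1^i\,\sigma_2^j\,\overline{\sigma_3^k\,\sigma_4^l}
=A_{1234}\,\delta^{ik}\delta^{jl}+A_{1243}\,\delta^{il}\delta^{jk}+O(\ve).
\end{equation}
Here $A_{1234}=0$ if $m_1\ne m_3$, and otherwise
\begin{equation}\label{eqA}
A_{1234}=(\sigma_1,\sigma_3)(\sigma_2,\sigma_4)+O(1/n).
\end{equation}
Under {\rm(G)} the error in \eqref{eqA} is $O(\ve)$. Finally, if $\sigma,\sigma'$ are unit vectors of degree $m$ with $1\le m\le N$, then $\xi=D_{m+1}^{-1}C_m(\sigma\otimes\bar\sigma')$ satisfies $\|\xi^\circ\|=O(n^{-1/2})$.
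\end{thm}

Until the last step of the proof we normalize all forms by $\|\sigma_i\|_4=1$ instead.

\subsection{The crossing relations}
Let $F^1,\dots,F^4$ be the Taylor series attached to the four forms, keeping in $F^i$ only the terms of degree greater than $m_i$. The integral below is a $U(n)$-invariant formal series in $x_1,x_2,\bar x_3,\bar x_4$. By classical invariant theory it is a series in the products $x_{ik}=x_i\cdot\bar x_k$:
\[
\int F^1(x_1)F^2(x_2)\overline{F^3(x_3)F^4(x_4)}=\sum c(j,a,b,l)\,x_{13}^j\,x_{14}^a\,x_{23}^b\,x_{24}^l .
\]
The indices are non-negative and satisfy $j+a>m_1$, $b+l>m_2$, $j+b>m_3$ and $a+l>m_4$. Exchanging $\sigma_3$ and $\sigma_4$ replaces $(j,a,b,l)$ by $(a,j,l,b)$. Exchanging $\sigma_1$ and $\sigma_2$ replaces it by $(b,l,j,a)$.

The integral of a derivative vanishes. We apply $\nb_k$, respectively $\nabla_k$, to the integrand and use \eqref{rules}. Taking the coefficient of the vector $x_1$, respectively $\bar x_3$, we obtain
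\begin{align}
(j+a-m_1)\,c(j,a,b,l)&=(j+1)\,c(j+1,a,b,l)+(a+1)\,c(j,a+1,b,l),\label{W1}\\
(j+b-m_3)\,c(j,a,b,l)&=(j+1)\,c(j+1,a,b,l)+(b+1)\,c(j,a,b+1,l).\label{W3}
\end{align}

Next we write the coefficients as inner products. Split $\bc^n=\bc^q\oplus E\oplus\tilde E$ into coordinate subspaces, with $e_1,e_2\in\bc^q$ and $\dim E=\dim\tilde E=p=\lfloor n/3\rfloor$. Let $f^{13}_{j,a,b}$ be the coefficient of $s^a\bar t^{\,b}$ in
\[
F^1_{j+a}(v+se_1)\,\overline{F^3_{j+b}(v+te_2)},
\]
averaged over the unit vectors $v\in E$. It is a function on $\Gamma\backslash L$. Define $\tilde f^{13}_{j,a,b}$ in the same way with $\tilde E$; it has the same norm. Lemma \ref{apriori} gives
\begin{equation}\label{crude}
\|f_{j,a,b}\|\le 8^{\,j+(a+b)/2}.
\end{equation}
Since $v+te_2$ has no first coordinate and $v+se_1$ has no second one, \eqref{rules} gives
\begin{equation}\label{raise}
\nabla_1f_{j,a,b}=(a+1)f_{j,a+1,b},\qquad \nb_2f_{j,a,b}=(b+1)f_{j,a,b+1}.
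\end{equation}

Now substitute $x_1=v+se_1$, $x_3=v+te_2$, $x_4=v'+s'e_1$ and $x_2=v'+t'e_2$. Then $x_{13}=x_{24}=1$, $x_{14}=s\bar s'+v\cdot\bar v'$ and $x_{23}=t'\bar t+v'\cdot\bar v$. Taking first $v'\in\tilde E$ and then $v'\in E$, we find
\begin{align}
\langle f^{13}_{j,a,b},\tilde f^{42}_{l,a,b}\rangle&=c(j,a,b,l),\label{B1}\\
\langle f^{13}_{j,a,b},f^{42}_{j,a,b}\rangle&=\sum_{i=0}^j w_i\,c(j-i,a+i,b+i,j-i).\label{B2}
\end{align}
The mean of $|v\cdot\bar v'|^{2i}$ is $\binom{p+i-1}i^{-1}$. Hence $w_0=1$ and, for $i\ge1$,
\begin{equation}\label{wi}
w_i=\binom{a+i}i\binom{b+i}i\binom{p+i-1}i^{-1}\le\Big(\frac{(a+1)(b+1)\,i}{p}\Big)^i .
\end{equation}

\subsection{A single form}
In this subsection the four forms are equal, of admissible degree $m$.

\begin{lemma}\label{spherical}
Let $j>m$ and $1\le a,b\le 4n^{1/20}$. Then
\[
(a+1)\|f_{j,a+1,b}\|^2\ge(a-\tfrac14)\|f_{j,a,b}\|^2,
\]
and likewise with the roles of $a$ and $b$ exchanged. Under {\rm(G)} one may replace $a-\frac14$ by $a+\frac18$.
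\end{lemma}

\begin{proof}
The function $f_{j,0,0}$ is a spherical vector for the subgroup $SU(q,1)$. So consider a spherical vector $f$ in an irreducible unitary representation of $SU(q,1)$, and put $\sum_{k\le q}\|\nabla_kf\|^2=\lambda\|f\|^2$. Let $h=\nabla_1^a\nb_2^bf$ and $\nu_{a,b}=\|h\|^2$. Then
\begin{equation}\label{JW}
\frac{\nu_{a+1,b}}{a+1}=\frac{\lambda+a(q+a)}{q+a+b}\,\nu_{a,b}.
\end{equation}

This formula is classical (see \cite{JW}), and it can be checked as follows. The vector $h$ is an extreme weight vector of $U(q)$-type $(a,0,\dots,0,-b)$. For $3\le k\le q$, invariance under $U(q)$ gives
\[
\|\nabla_kh\|^2=\nu_{a+1,b}/(a+1),\qquad \|\nb_kh\|^2=\nu_{a,b+1}/(b+1).
\]
By \eqref{comm} these two numbers differ by $(a-b)\nu_{a,b}$, and $\|\nabla_2h\|^2=\nu_{a,b+1}+(a-2b)\nu_{a,b}$. Therefore
\[
\sum_{k\le q}\|\nabla_kh\|^2=(q+a+b)\frac{\nu_{a+1,b}}{a+1}+b(b-a-1)\nu_{a,b}.
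\]
The Casimir operator has the same eigenvalue on $h$ as on $f$. This shows that the same sum equals $(\lambda+a(q+a)+b(b-a-1))\nu_{a,b}$, and \eqref{JW} follows.

The factor in \eqref{JW} is at least $a-ab/q+\lambda/(q+a+b)$. We decompose $f_{j,0,0}$ under $SU(q,1)$ and use \eqref{raise}. In all cases $\lambda\ge0$. Under (G) we have $\lambda\ge3q/16$ on the orthogonal complement of the constants, and the constants are killed by $\nabla_1$.
\end{proof}

The next lemma is the heart of the proof. The crossing relation asks for the ratio $j-m/2$ where Lemma \ref{spherical} requires a larger one. So the norms involved must nearly vanish.

\begin{lemma}\label{single}
If $m<j\le n^{1/20}$ and $1\le a,b\le j$, then $\|f_{j,a,b}\|^2\le n^{-j/7}$.
\end{lemma}

\begin{proof}
Put $Y_j=\|f_{j,j,j}\|^2$. Since $(a+1)/(a-\frac14)\le(a+1)^2/a^2$, Lemma \ref{spherical} gives
\begin{equation}\label{mono}
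\|f_{j,a,b}\|^2\le j^4Y_j\qquad(1\le a,b\le j,\ \ m<j\le4n^{1/20}).
\end{equation}

Let $m<j\le2n^{1/20}$. By symmetry $c(j+1,j,j,j)=c(j,j+1,j,j)$, so \eqref{W1} becomes
\begin{equation}\label{key}
(j+1)\,c(j,j+1,j,j)=(j-\tfrac m2)\,c(j,j,j,j).
\end{equation}
On the other hand, since $m$ is admissible, Lemma \ref{spherical} gives
\[
\tfrac18Y_j\le(j+1)\|f_{j,j+1,j}\|^2-(j-\tfrac m2)\|f_{j,j,j}\|^2 .
\]
Expand the two norms by \eqref{B2}. The terms with $i=0$ cancel, by \eqref{key}. The other terms involve, for $a=j$ or $a=j+1$, the coefficients
\begin{align*}
c(j-i,a+i,j+i,j-i)&=c(a+i,j-i,j-i,j+i)\\
&=\langle f_{a+i,j-i,j-i},\tilde f_{j+i,j-i,j-i}\rangle .
\end{align*}
For $i<j$ the modulus is at most $(2j)^4\max(Y_{j+i},Y_{j+i+1})$, by \eqref{mono}. For $i=j$ it is at most $8^{4j+1}$, by \eqref{crude}. Since $w_i\le(6j^3/p)^i$ and $j^8=O(n^{2/5})$, we get
\begin{equation}\label{rec}
Y_j\le\sum_{i=1}^{j-1}n^{-i/2}\max(Y_{j+i},Y_{j+i+1})+n^{-j/2}.
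\end{equation}

Fix $r$ with $m<r\le n^{1/20}$. We claim that
\[
Y_j\le8^{16r}n^{(j-2r)/5}\qquad(r\le j\le4r).
\]
For $j\ge2r$ this follows from \eqref{crude}. For smaller $j$ it follows from \eqref{rec} by descending induction, because $\sum_{i\ge1}n^{-i/2+(i+1)/5}\le\frac12$ and $n^{-j/2}\le\frac12n^{-r/5}$. In particular $Y_r\le8^{16r}n^{-r/5}$, and \eqref{mono} completes the proof.
\end{proof}

\subsection{Two different forms}

\begin{lemma}\label{mixed}
Let $m_1,m_3$ be admissible. If $0\le a,b\le J$ and $(a,b)\ne(0,0)$, then $\|f^{13}_{J,a,b}\|\le n^{-J/75}$.
\end{lemma}

\begin{proof}
Put $\mu=m_1-m_3-a+b$. The operators $[\nabla_1,\nb_1]$ and $[\nb_2,\nabla_2]$ multiply $f^{13}_{J,a,b}$ by $a-\mu$ and $b+\mu$ respectively. These integers have positive sum. By symmetry we may suppose that $a-\mu\ge1$, and this remains true when $a$ increases. Hence \eqref{comm} and \eqref{raise} give
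\[
\|f^{13}_{J,a,b}\|\le J!\,\|f^{13}_{J,J,b}\|.
\]
Apply \eqref{B2} to the forms $\sigma_1,\sigma_3,\sigma_3,\sigma_1$, exchange the last two, and use \eqref{B1}. This gives
\[
\|f^{13}_{J,J,b}\|^2=\sum_{i=0}^Jw_i\,\langle f^{11}_{J+i,J-i,J-i},\tilde f^{33}_{b+i,J-i,J-i}\rangle,
\]
where $w_i\le n^{-i/2}$. By \eqref{crude} both factors have norm at most $8^{2J}$. For $i<J$, the first has norm at most $n^{-J/14}$ by Lemma \ref{single}. So the sum is at most $n^{-J/15}$. Finally $J!\le n^{J/50}$, and $\frac1{30}-\frac1{50}=\frac1{75}$.
\end{proof}

\subsection{Proof of Theorem \ref{wick}}
The moments of the $\sigma_i$ are described by the coefficients $c(j,a,b,l)$ with
\[
j+a=m_1+1,\quad b+l=m_2+1,\quad j+b=m_3+1,\quad a+l=m_4+1 .
\]
There are at most $N+2$ of them. Each of their monomials is the kernel of an operator of norm at most one, namely a permutation of tensor factors followed by symmetrization. The monomial with $a=b=0$ occurs only if $m_1=m_3$. It gives the first term of \eqref{eqwick}, with $A_{1234}=c(m_1+1,0,0,m_2+1)$. The monomial with $j=l=0$ gives the second term.

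Consider any other coefficient, so that $(a,b)\ne(0,0)$ and $(j,l)\ne(0,0)$. Apply \eqref{W3} repeatedly, stopping in each term as soon as $j$ or $b$ reaches $J$. The multipliers are positive, and their sum is at most
\[
\prod_{t=m_3+1}^{2J}\frac{t+2}{t-m_3}=\binom{2J+2}{m_3+2}\le4^{J+1}.
\]
A final term with $j=J$ has modulus at most $8^{2J}n^{-J/75}$, by \eqref{B1}, \eqref{crude} and Lemma \ref{mixed}. The same holds when $b=J$, after exchanging $\sigma_1$ and $\sigma_2$. This proves \eqref{eqwick}, with the error $O(\ve\prod\|\sigma_i\|_4)$ for an arbitrary normalization. In particular, if the four forms equal $\sigma$ and we write $A=A_{1234}\ge0$, then
\begin{equation}\label{L4}
\|\sigma\|_4^4=(2+O(\ve))A .
\end{equation}
It remains to evaluate $A_{1234}$ and to show that $\|\sigma\|_4=O(1)$ for unit vectors.

Assume (G), and let $m_1=m_3$. Apply the same procedure to $A_{1234}$. All the final terms are bounded as before, except
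\[
\binom J{m_1+1}c(J,0,0,m_2+1)=\binom J{m_1+1}\langle f^{13}_{J,0,0},\tilde f^{42}_{m_2+1,0,0}\rangle .
\]
By (G) and \eqref{raise}, the distance from $f^{13}_{J,0,0}$ to its mean is at most $3\|f^{13}_{J,1,0}\|$. Lemma \ref{mixed} and \eqref{two} now give
\[
A_{1234}=(\sigma_1,\sigma_3)(\sigma_2,\sigma_4)+O\big(\ve\textstyle\prod\|\sigma_i\|_4\big).
\]
With \eqref{L4} this shows that $\|\sigma\|_4^4\le3$ for unit vectors. So \eqref{eqwick} and \eqref{eqA} hold, with errors $O(\ve)$.

For a general lattice, the Hodge index theorem takes the place of (G). Let $\sigma$ be a unit vector of degree $m$, $1\le m\le N$. Put $\xi=D_{m+1}^{-1}C_m(\sigma\otimes\bar\sigma)$ and $u=\Lambda\xi$, so that $\int u=1$. What we have proved, together with \eqref{HS} and \eqref{L4}, gives
\[
\int u^2=A\Big(1+\frac1{D_{m+1}}+O(\ve)\Big),\qquad
\int|\xi|^2=A\Big(\frac1n+\frac1{D_m}+O(n^{CN}\ve)\Big).
\]
Since $m\ge1$ we have $D_m\ge n$, and so $\int|\xi|^2\le\frac3n\int u^2$. Formula \eqref{index} now reads
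\[
\|\xi^\circ\|^2+\|u-1\|^2+\frac1n=\int|\xi|^2\le\frac3n\big(1+\|u-1\|^2\big).
\]
Hence $\|\xi^\circ\|$ and $\|u-1\|$ are $O(n^{-1/2})$, while $A$ and $\|\sigma\|_4$ are $O(1)$.

Polarization gives the last assertion of the theorem. It also shows that, for $m_1=m_3$, the function $u_{13}=D_{m_1+1}^{-1}\sum_i\sigma_1^i\overline{\sigma_3^i}$ is within $O(n^{-1/2})$ of its mean $(\sigma_1,\sigma_3)$. Thus
\[
\int u_{13}u_{24}=(\sigma_1,\sigma_3)(\sigma_2,\sigma_4)+O(1/n).
\]
By \eqref{eqwick} the left side is $A_{1234}+O(1/n)$. This proves \eqref{eqA}. \qed

\section{General rigidity results}

\subsection{Cup products}
Let $\phi$ be a harmonic $\fg$-valued one-form such that $[\phi,\phi]$ is exact. By Theorem \ref{ES} we can write
\[
\phi=\phi'+\bar\phi',\qquad \phi'=\sum_a x_a\circ\sigma_a,
\]
with $\sigma_a\in\cH_{m_a}$ and $x_a\in\Hom_L(P_{m_a},\fg^\bc)$. The $\sigma_a$ of a given degree $m$ can be chosen orthonormal and at most $d_m$ in number. Put $y_a=\bar x_a\in\Hom_L(\bar P_{m_a},\fg^\bc)$. Let $\fa_0$, respectively $\fa_+$, be the span of the images of the $x_a$ and $y_a$ with $m_a=0$, respectively $m_a\ge1$.

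Let $W_{s,t}$ be the irreducible module of trace-free tensors in $P_s\otimes\bar P_t$. Then $P_m\otimes\bar P_{m'}$ is the sum of the $W_{m-j,m'-j}$ with $0\le j\le\min(m,m')$.

\begin{prop}\label{brackets}
\begin{enumerate}
\item Under the hypotheses of Theorem \ref{main2}, the space $\fa_0+\fa_+$ is abelian.
\item Under the hypotheses of Theorem \ref{main1}:
\begin{enumerate}
\item $[x_a,x_b]=0$ if $m_a+m_b\ge1$;
\item $[x_a,y_b]$ vanishes on every component $W_{s,t}$ with $s,t\ge1$;
\item $[\fa_0,\fa_+]\subset[\fa_+,\fa_+]$.
\end{enumerate}
\end{enumerate}
\end{prop}

In case (2), Theorem \ref{wick} does not apply to forms of degree zero. The following lemma will stand in for it. On two-forms we use the norm given by $|\theta\wedge\theta'|^2=|\theta|^2|\theta'|^2-|\langle\theta,\theta'\rangle|^2$.

\begin{lemma}\label{zero}
Let $1\le m\le N$. Let $\sigma_c\in\cH_m$ be orthonormal and at most $N$ in number, and let $\alpha_c\in\cH_0$. Put $\eta=\sum\sigma_c\otimes\bar\alpha_c$. Then both $Q(\eta,\eta)$ and $\|\sum\alpha_c\wedge\sigma_c\|^2$ lie between $\frac12$ and $2$ times $D_{m+1}\sum\int|\alpha_c|^2$.
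\end{lemma}

\begin{proof}
Put $\xi_{ce}=D_{m+1}^{-1}C_m(\sigma_c\otimes\bar\sigma_e)$ and $\zeta_{ce}=\alpha_c\otimes\bar\alpha_e$. Regrouping the four factors, we see that the two quantities are
\[
-D_{m+1}\sum Q(\xi_{ce},\zeta_{ce})\quad\text{and}\quad -D_{m+1}\sum Q(\xi_{ce},\zeta_{ec}).
\]
If $\zeta=\alpha\otimes\bar\alpha$, then $Q(\zeta,\zeta)=0$, and \eqref{index} gives $\|\zeta^\circ\|\le\int|\alpha|^2$. By polarization and scaling, $\|\zeta_{ce}^\circ\|^2=O(\int|\alpha_c|^2\int|\alpha_e|^2)$. We also have $\int\Lambda\xi_{ce}=\delta_{ce}$ and $\|\xi_{ce}^\circ\|=O(n^{-1/2})$. By \eqref{index}, both quantities are $(1+O(Nn^{-1/2}))D_{m+1}\sum\int|\alpha_c|^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{brackets}]
In case (1), condition (G) holds by Lemma \ref{gap}. There are at most $2^N$ forms $\sigma_a$, and their degrees are at most $N$ because $\dim P_m\ge2^{\min(m,n)}$. In this case we call all the indices $a$ \emph{good}. In case (2) we call $a$ good if $m_a\ge1$; there are then at most $N$ good indices, of degree at most $N$. In both cases Theorem \ref{wick} applies to good indices. Moreover the error in \eqref{eqA}, multiplied by the square of the number of good indices, tends to zero as $n\to\infty$.

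Let $W$ be an irreducible module and let $\beta:\fg^\bc\to W$ be an $L$-map. The form $\beta[\phi,\phi]$ is exact, and each of its three type components is closed. We pair it with the conjugate of one of these components, times $\omega^{n-2}$. This gives
\begin{equation}\label{vanish}
\beta[\phi',\phi']=0,\qquad Q\big(\beta[\phi',\bar\phi'],\beta[\phi',\bar\phi']\big)=0 .
\end{equation}
Here we use that the values of the first form do not involve $z_0$, and that those of the second involve $z_0$ and $\bar z_0$ equally often. On such tensors the invariant Hermitian form agrees with the metric.

\emph{Step 1: type $(2,0)$.} The module $P_{m_a}\otimes P_{m_b}$ is multiplicity free. Hence
\[
\beta[x_a\sigma_a,x_b\sigma_b]=\kappa_{ab}\,T_{ab}(\sigma_a\otimes\sigma_b)
\]
for some $\kappa_{ab}\in\bc$. Here $T_{ab}$ is the exterior product followed by the orthogonal projection of the coefficients on $W$; it depends only on $m_a$ and $m_b$. Only the pairs with $W\subset P_{m_a}\otimes P_{m_b}$ occur, and for these $m=m_a+m_b$ is determined by $W$. We claim that
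\begin{equation}\label{gamma}
\gamma_{ab}:=\|T_{ab}\|_{HS}^2\ge\frac1{m!}\binom n{m+2}\ge\frac{n^{m+2}}{(m+2)^{2m+2}}\ge1 .
\end{equation}

Indeed $z_1^{m_a}\otimes z_2^{m_b}$ generates $P_{m_a}\otimes P_{m_b}$, so its projection on $W$ is not zero. This projection is given by a central idempotent of the symmetric group, so its squared norm is an integer multiple of $1/m!$. Thus $|T_{ab}(z_1^{m_a+1}\otimes z_2^{m_b+1})|^2\ge1/m!$. The top eigenspace of $T_{ab}^*T_{ab}$ is a $U(n)$-module of $(m+2)$-tensors, so it has dimension at least $\binom n{m+2}$. This proves \eqref{gamma}.

Let $\eta_+$ be the sum of the terms $\kappa_{ab}T_{ab}(\sigma_a\otimes\sigma_b)$ with $a$ and $b$ good. The bracket of one-forms is symmetric, so the two main terms of \eqref{eqwick} contribute equally to $\|\eta_+\|^2$. Therefore
\begin{equation}\label{lower}
\begin{split}
\|\eta_+\|^2&=2\sum\kappa_{ab}\bar\kappa_{ce}A_{abce}\gamma_{ab}+O\Big(n^{CN}\ve\sum|\kappa_{ab}|^2\Big)\\
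&\ge\sum|\kappa_{ab}|^2\gamma_{ab},
\end{split}
\end{equation}
the sums being over good indices. In case (1) we have $\eta_+=0$ by \eqref{vanish}, so all the $\kappa_{ab}$ vanish. The same holds in case (2) if $W$ is not one of the $P_m$, since then only good indices occur.

\emph{Step 2: type $(2,0)$ with $W=P_m$, $m\ge1$, in case (2).} Now \eqref{vanish} reads $\eta_++\eta_0=0$. Here $\eta_0=\sum_{m_c=m}\alpha_c\wedge\sigma_c$ collects the terms with a factor of degree zero. If there is no such $c$, we conclude as in Step 1. So assume that $m\le N$.

Let $1\le m_a\le m_b$ and $m_a+m_b=m_c=m$. Regrouping the four factors gives
\[
\int\langle T_{ab}(\sigma_a\otimes\sigma_b),\alpha_c\wedge\sigma_c\rangle
=-Q\big(\sigma_a\otimes\bar\alpha_c,\ C_{m_b}(\sigma_c\otimes\bar\sigma_b)\big).
\]
The forms on the right have coefficients in the non-trivial module $P_{m_a}$, so the Cauchy--Schwarz inequality holds for $Q$. By Lemma \ref{zero}, the first has $Q$-square at most $2n^{m_a+1}\int|\alpha_c|^2$. By Theorem \ref{wick} and \eqref{HS}, the second has squared $L^2$-norm at most $2D_{m+1}D_{m_b+1}/D_{m_b}\le2nD_{m+1}$. Using \eqref{gamma} and $2m+2\le6m_b$, we see that the squared modulus of the integral is at most
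\[
4\Big(\frac{(N+2)^6}n\Big)^{m_b}\gamma_{ab}\,D_{m+1}\int|\alpha_c|^2 .
\]
With \eqref{lower} and Lemma \ref{zero}, this gives
\[
\Big|\int\langle\eta_+,\eta_0\rangle\Big|\le3N^{3/2}n^{-2/5}\,\|\eta_+\|\,\|\eta_0\|.
\]
Since $\eta_0=-\eta_+$, both forms vanish. By \eqref{lower} and Lemma \ref{zero}, all the $\kappa_{ab}$ are zero. As $\beta$ was arbitrary, we have proved (2a), and also that $[x_a,x_b]=0$ for all $a,b$ in case (1).

\emph{Step 3: type $(1,1)$.} Let $W=W_{s,t}$, and let $\pi$ be the orthogonal projection of the coefficients from $P_s\otimes\bar P_t$ on $W$. With new constants $\kappa_{ab}$ we have
\[
\eta:=\beta[\phi',\bar\phi']=\sum\kappa_{ab}\,\pi C_j(\sigma_a\otimes\bar\sigma_b),
\]
where $m_a=s+j$ and $m_b=t+j$ in each term. Assume that we are in case (1), or that $s,t\ge1$. Then all the indices are good, and we compute $Q(\eta,\eta)$ by \eqref{eqwick}.

One of the two main terms pairs $\sigma_a$ with $\bar\sigma_b$. It occurs only if $s=t$, and it is a combination of values of $Q$ on the constant functions $\int\pi C_j(\sigma_a\otimes\bar\sigma_a)$. These are closed forms, being averages of closed forms. If $W$ is non-trivial, they have no harmonic part by Kuga's lemma, so this term vanishes. If $W$ is trivial, we are in case (1). The term is then $Q(\int\eta,\int\eta)+O(n^{CN}\ve\sum|\kappa_{ab}|^2)$. Here $\int\eta$ is a multiple of $\omega$, and it is zero because $\beta[\phi,\phi]\wedge\omega^{n-1}$ is exact.

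The other main term is $\sum\kappa_{ab}\bar\kappa_{ce}A_{aecb}\,\gamma'_j$. Here $\gamma'_j$ is the sum of $|\pi\theta|^2-|\Lambda\pi\theta|^2$, as $\theta$ runs over the images under $C_j$ of an orthonormal basis. To bound it, write $\theta\in S_{s+1}\otimes\bar S_{t+1}$ as $\theta_0+\theta_1$, with $C_1\theta_0=0$ and $\theta_1\perp\ker C_1$. The commutator of $\sum\partial_k\bar\partial_k$ and $|z|^2$ is $n$ plus the total degree. In terms of tensor norms this gives
\[
n|\theta_1|^2\le(s+1)(t+1)|C_1\theta|^2.
\]
Moreover $\pi\theta_0=\theta_0$, $\Lambda\theta_0=0$ and $|\Lambda\pi\theta_1|^2\le n|\theta_1|^2$. Therefore
\[
|\pi\theta|^2-|\Lambda\pi\theta|^2\ge|\theta|^2-(n+1)|\theta_1|^2\ge|\theta|^2-2(N+1)^2|C_1\theta|^2 .
\]
By \eqref{HS}, and since $D_j/D_{j+1}\le(j+1)/n$, it follows that
\[
\gamma'_j\ge\frac{D_{m_a+1}D_{m_b+1}}{D_j}\Big(1-\frac{2(N+1)^3}{n}\Big)\ge1 .
\]
Hence $Q(\eta,\eta)\ge\frac12\sum|\kappa_{ab}|^2$. By \eqref{vanish} all the $\kappa_{ab}$ vanish. This proves (1) and (2b).

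\emph{Step 4: proof of (2c).} By (2a) and complex conjugation, it is enough to treat $[x_c,y_b]$ with $m_c=m\ge1$ and $m_b=0$. Let $\beta:\fg^\bc\to P_m$ be any $L$-map vanishing on $[\fa_+,\fa_+]$. Then
\[
\beta[\phi',\bar\phi']=\sum_{m_c=m}\sigma_c\otimes\bar\alpha_c,\qquad \alpha_c=\sum_{m_b=0}\bar\kappa_{cb}\,\sigma_b .
\]
By \eqref{vanish} and Lemma \ref{zero}, all the $\alpha_c$ vanish. So $\beta$ kills the image of $[x_c,y_b]$. This image is zero or a copy of $P_m$, and it must therefore lie in $[\fa_+,\fa_+]$.
\end{proof}

\subsection{Proof of Theorem \ref{main2} and Corollary \ref{free}}

\begin{lemma}\label{noadj}
Let $\fh\subset\fg$ be an $L$-invariant subalgebra with no submodule isomorphic to $\fl$, and let $H$ be the corresponding connected subgroup. Then every homomorphism $\gamma\mapsto h(\gamma)\rho(\gamma)$ with $h(\gamma)\in H$ is almost standard.
\end{lemma}

\begin{proof}
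The algebra $\fl$ acts on the semisimple algebra $\fh/\rad\fh$ by inner derivations, that is, through an equivariant map $\fl\to\fh/\rad\fh$. By hypothesis this map is zero, so $[\fl,\fh]\subset\rad\fh$. Put $\fq=d\rho(\fl)+\fh$. Then
\[
[\fl,\fh]=[\fl,[\fl,\fh]]\subset[\fq,\rad\fq],
\]
and the last space is an ideal of $\fq$ consisting of nilpotent matrices.

Let $U\rtimes R$ be a Levi decomposition of the Zariski closure of $H\rho(L)$, with $\rho(L)\subset R$. We have just seen that the projection of $H$ to $R$ commutes with $\rho(L)$. Take for $\chi(\gamma)$ the projection of $h(\gamma)$, and put $u=h\chi^{-1}$.
\end{proof}

Assume the hypotheses of Theorem \ref{main2}. Let $\rho'$ be close to $\rho|_\Gamma$, and let $\phi$ be the form given by Proposition \ref{kuranishi}. By Proposition \ref{brackets}(1), the real points of $\fa_0+\fa_+$ form an abelian $L$-invariant subalgebra $\fh$, and $\phi$ takes values in it. Proposition \ref{kuranishi}(2) gives the first assertion. The module $\fh$ is a sum of trivial modules and of modules $(S^mV)_{\mathbb R}$, so Lemma \ref{noadj} gives the second. Under the last hypothesis of the theorem we have $\fa_+=0$, and $\fh$ centralizes $\rho(L)$. This proves Theorem \ref{main2}.

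If $\Gamma$ had a non-abelian free quotient, it would have homomorphisms to $SU(2)$ with non-abelian image arbitrarily close to the trivial one. Theorem \ref{main2}, with $\rho$ trivial, excludes this. A non-constant holomorphic map to a curve of genus at least two sends $\Gamma$ onto a subgroup of finite index in the surface group, and such a subgroup has a non-abelian free quotient. This proves Corollary \ref{free}. \qed

\subsection{Proof of Theorem \ref{main1}}
Let $\phi$ be attached to $\rho'$ as before. By Proposition \ref{kuranishi} and Lemma \ref{noadj}, it is enough to show that the algebra generated by $\fa_0+\fa_+$ has only constituents $P_m$ and $\bar P_m$. By Proposition \ref{brackets}(2c), $\fa_0$ normalizes the algebra generated by $\fa_+$. Also $\fa_0$ generates a trivial module. So we need only consider the algebra generated by $\fa_+$.

We regard an $L$-map $x:P_m\to\fg^\bc$ as the equivariant polynomial $x(v)=x(v^m)$ in $v\in V^*$. In the same way an $L$-map $y:\bar P_m\to\fg^\bc$ is a polynomial $y(w)$ in $w\in V$. Call \emph{system} a set of such maps $x$ and $y$, all of positive degree, with two properties:
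\begin{itemize}
\item the values of the $x$'s commute with one another, and so do those of the $y$'s;
\item each $[x(v),y(w)]$ is divisible by $\langle v,w\rangle^{\min(\deg x,\deg y)}$.
\end{itemize}
By (2a) and (2b), the $x_a$ and $y_a$ of positive degree form a system.

Let $x$ and $y$ belong to a system, with degrees $r\ge s$; the other case is symmetric. Write $[x(v),y(w)]=\langle v,w\rangle^s z(v)$. For $x'$ in the system, the Jacobi identity gives
\[
\langle v,w\rangle^s\,[x'(v'),z(v)]=[x(v),[x'(v'),y(w)]].
\]
If $v$ and $v'$ are independent, choose $w$ with $\langle v,w\rangle=1$ and $\langle v',w\rangle=0$. The right side then vanishes. Hence the values of $z$ commute with those of every $x'$. If $r=s$, then $z$ is an $L$-fixed vector, and by symmetry it commutes with the whole system.

If $r>s$, then $z$ can be added to the system. Indeed, with $w$ chosen as above, $z(v)=[x(v),y(w)]$. For $y'$ in the system, of degree $s'$, and for arbitrary $w$, we have
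\[
\langle v,w\rangle^s\,[z(v),y'(w')]=[[x(v),y'(w')],y(w)].
\]
So $[z(v),y'(w')]$ is divisible by $\langle v,w'\rangle^{\min(r,s')}$, which gives the second property. In particular $z(v')$ commutes with $y(w)$ when $\langle v',w\rangle=0$. It also commutes with $x(v)$, and therefore with $z(v)$. This gives the first property.

Now enlarge our system so that the span $\fb$ of its values is as large as possible. Let $\mathfrak c$ be the algebra of $L$-fixed vectors commuting with $\fb$. We have shown that $[\fb,\fb]\subset\fb+\mathfrak c$. Thus $\fb+\mathfrak c$ is a subalgebra containing $\fa_+$, and it has only constituents $P_m$ and $\bar P_m$. Hence $\rho'$ is almost standard.

Finally, suppose that $G$ is semisimple and that $U$ is not trivial. By the Borel--Tits theorem, $\rho(L)$ lies in a proper parabolic subgroup, and hence in a Levi factor of it. It then centralizes a non-trivial split torus, so $Z_G(L)$ is not compact. This proves the last assertion. \qed

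\section{Embeddings in classical groups}\label{examples}

\subsection{Tensor constructions}
Say that a complex $L$-module $\mathcal E$ has \emph{size at most $k$} if it is a sum of at most $k$ irreducible modules $\mathcal E_i$, each contained in some $V^{\otimes r}\otimes V^{*\otimes s}$ with $r+s\le k$. Let $G\subset GL(\mathcal E)$ be any real algebraic subgroup containing the image of $L$.

Then $\fg^\bc$ embeds in a sum of $2k^2$ modules of the form $\Hom(\mathcal E_i,\mathcal E_j)$. By Pieri's rule, $S^mV$ occurs at most once in each of them, and only if $m\le2k$. The center of $L$ determines $m$ modulo $n+1$. Hence $\sum_{m\ge1}md_m\le4k^3$ as soon as $n\ge2k$. Theorem \ref{main1} gives the following.

\begin{cor}\label{tensor}
Let $\mathcal E$ have size at most $k$, and let $n\ge\max(n_0,(4k^3)^{60})$. Then for every $\Gamma$, and for every $G\subset GL(\mathcal E)$ as above, all small deformations of $\Gamma\to G$ are almost standard.
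\end{cor}

This covers the natural embeddings in $SL(n+1+r,\bc)$, $Sp(2n+2+2r,\bc)$ and $SO(2n+2+r,\bc)$ for fixed $r$, where \eqref{pos} does not apply. For congruence lattices of simple type, Theorem \ref{main2} allows $r$ to be any fixed power of $n$.

\subsection{An embedding in $SU(2n,3)$}
Let $\mathcal E=V\oplus\bar V\oplus\bc$, where the last line is negative, and let $G=SU(\mathcal E)=SU(2n,3)$. The centralizer of $L$ is a compact torus. For $n\ge3$ we have $d_1=2$, $d_2=1$, and $d_m=0$ for $m\ge3$. The three summands come from maps
\[
\psi:\bc\to V,\qquad \psi:\bar V\to\bc,\qquad \psi:\bar V\to V .
\]
The corresponding element of $\fg$ is $X=\psi-\psi^\dagger$, where $\dagger$ is the adjoint for the indefinite form. We have $[X,iX]=2i[\psi,\psi^\dagger]$.

Take $\psi$ non-zero in the part $S^m(\bc^n)$. The traces of $[\psi,\psi^\dagger]$ on the three blocks are then positive multiples of
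\[
(-1,0,1),\qquad(0,1,-1),\qquad(1,-1,0)
\]
respectively. These vectors add up to zero, so no invariant linear form satisfies \eqref{pos}. Theorem \ref{main1} applies nevertheless.

\begin{cor}
For all large $n$ and every $\Gamma$, all small deformations of $\Gamma\subset SU(n,1)\subset SU(2n,3)$ are standard.
\end{cor}

\begin{rem}
Theorem \ref{main2} and Corollary \ref{free} hold, with the same proof, for every $\Gamma$ satisfying {\rm(G)}. The constant $n_0$ is effective but large, and we have not optimized the exponent $1/60$. The method gives no information for small $n$. We do not know whether, for a fixed large $n$, the bound on the size of $G$ can be removed.
\end{rem}

\end{document}
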